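# Almost flat relative bundles of finite rank and the MF quotient of the fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kubota's almost monodromy correspondence matches almost flat (stably) relative bundles with relative quasi-representations. We determine which rational K-classes occur. Given a γ-element, and an amenable kernel in the stable case, they are exactly the classes coming from the largest MF quotients of the fundamental groups. We also replace the C\*-algebra coefficients in Kubota's enlargeability theorem by ℂ whenever the deck groups are MF. Some such hypothesis is necessary: we construct closed aspherical enlargeable manifolds of finite K-area.

## 1. Results

Groups are countable, and (co)homology is rational unless stated otherwise. Fix a free ultrafilter ω. A *matrix ultraproduct* is an operator-norm ultraproduct $Q=\prod_\omega M_{d_n}$. A group is *MF* if it embeds in some $U(Q)$. Let $G_{MF}$ be the quotient of $G$ by the common kernel of all homomorphisms to such groups $U(Q)$. It is the largest MF quotient of $G$ (Lemma 3), and it is functorial in $G$.

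Let $X$ be a finite simplicial complex and $Y$ a full subcomplex. Let $V_\varepsilon(X)$, $V_\varepsilon(X,Y)$ and $V^s_\varepsilon(X,Y)$ be the rational spans of the Chern characters of finite-rank ε-flat bundles, relative bundles and stably relative bundles, in the sense of [K1]. These finite-dimensional spaces stabilize as $\varepsilon\to0$. Call the limits $AF(X)$, $AF(X,Y)$ and $AF^s(X,Y)$. As in Gromov's K-area, denominators may depend on ε.

### Previously known results

* Kubota [K1] proved the relative almost monodromy correspondence. He also proved that a compact spin manifold $M$ with area-enlargeable cylindrical completion $M_\infty$ carries ε-flat stably relative bundles of nonzero index [K1, Theorem 5.1]. As in the closed case [HS], their fibres are modules over C\*-algebras $A_\varepsilon$. For closed manifolds, finite-rank bundles were available for finite covers, and for the universal cover when $\pi_1$ is residually finite [G].
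* Gromov asked whether all rational K-classes of classifying spaces are almost flat (see [G, §4⅔] and [K2, §1]). Dadarlat [Da] proved this on finite subcomplexes for quasidiagonal groups with a γ-element. Groups that embed coarsely in Hilbert space have a γ-element [T].
* Kubota [K2] proved the stably relative analogue for $\Lambda\to\Gamma$, assuming residual amenability, a γ-element for Γ, and a torsion-free amenable kernel. For injective maps he obtained relative bundles.
* Willett [W] also classifies quasi-representations up to stable equivalence, for torsion-free Haagerup groups whose C\*-algebra is quasidiagonal and has the local lifting property. See [W] for related work of Dadarlat–Glebe and Weinberger–Wu–Yu. We treat existence only.

### New results

**Theorem A.** Let $X$ and $Y$ be connected. Put $\Gamma=(\pi_1X)_{MF}$ and $\Lambda=(\pi_1Y)_{MF}$, with induced map $\phi:\Lambda\to\Gamma$. Let $I(\Gamma)\subset H^{ev}(X)$ and $I(\Gamma,\phi\Lambda),\,I(\Gamma,\Lambda)\subset H^{ev}(X,Y)$ be the images of the cohomology of the corresponding classifying spaces and pairs.

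1. One always has
$$AF(X)\subset I(\Gamma),\qquad AF(X,Y)\subset I(\Gamma,\phi\Lambda),\qquad AF^s(X,Y)\subset I(\Gamma,\Lambda).$$
2. If Γ has a γ-element, the first two inclusions are equalities.
3. If in addition $\ker\phi$ is amenable, the third is an equality. If moreover $(X,Y)=(B\Gamma,B\Lambda)$, every element of $K^0(X,Y)$ has an ε-flat stably relative representative for every ε.
4. Amenability cannot be dropped from (3), even for residually finite groups with finite classifying spaces.

Thus quasidiagonality and residual amenability are replaced by the MF property, and (1) shows that the MF quotient is exactly what finite-rank bundles see. The class of groups is strictly larger (see the end of §5). The kernel may have torsion, and (2) needs no hypothesis on φ.

**Theorem B.** Let $M$ be a compact connected oriented Riemannian manifold of even dimension with collared boundary $N$, possibly empty or disconnected. Suppose $M_\infty=M\cup N\times[0,\infty)$ is area-enlargeable by means of regular covers with MF deck groups. Then for every $\varepsilon>0$ there is a *finite-rank* ε-flat stably relative bundle on $(M,N)$ whose class is a nonzero multiple of the Bott class β of an interior ball.

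For spin $M$, this is [K1, Theorem 5.1] with $A_\varepsilon=\mathbb C$. The proof allows any covers whose permutation representations are matricial in the sense of §3.

Call an $n$-manifold *hyperspherical* if for every $\delta>0$ it has a δ-Lipschitz map to $S^n$ of nonzero degree that is constant outside a compact set.

**Theorem C.** For every even $n\ge4$ there is a closed stably parallelizable $n$-manifold $M$ with hyperspherical universal cover such that all Chern numbers of all sufficiently flat finite-rank bundles on $M$ vanish. For $n\ge16$, $M$ can be chosen aspherical.

These manifolds are spin and enlargeable, but have finite K-area. So the MF hypothesis cannot be deleted from Theorem B, and Gromov's question has a negative answer even for closed aspherical manifolds.

The main new tool is Proposition 5. Earlier arguments compress a representation by almost invariant finite-rank projections, which requires quasidiagonality. We instead embed it in an ultraproduct of finite-dimensional Hilbert spaces, where every compact perturbation is already a sequence of matrices.

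## 2. Cocycles

Throughout, ε is smaller than a fixed universal constant.

An *ε-cocycle* on $X$ over a unital C\*-algebra $A$ is a family of unitaries $v_{ij}$, indexed by pairs of vertices spanning a simplex, such that $v_{ii}=1$, $v_{ji}=v_{ij}^*$, and $\|v_{ij}v_{jk}-v_{ik}\|\le\varepsilon$ on every simplex. In barycentric coordinates $t_i$, the matrix $e_v=(\sqrt{t_it_j}\,v_{ij})$ satisfies $\|e_v^2-e_v\|\le\varepsilon$. Let $p_v$ be its spectral projection for $(1/2,\infty)$, and write $[v]=[p_v]$.

An *ε-intertwiner* $u:v\to v'$ is a family of unitaries $u_i$ with $\|u_iv_{ij}u_j^*-v'_{ij}\|\le\varepsilon$. The polar part $\bar u$ of $p_{v'}\operatorname{diag}(u_i)p_v$ is a bundle isomorphism.

A *stably relative ε-cocycle* $\mathfrak v=(v^1,v^2,v^0,u)$ over $A$ consists of:

* a projection $z\in A$;
* ε-cocycles $v^1,v^2$ on $X$ over $zAz$;
* an ε-cocycle $v^0$ on $Y$ over $(1-z)A(1-z)$;
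* an ε-intertwiner $u:v^1|_Y\oplus v^0\to v^2|_Y\oplus v^0$.

It is *relative* if $z=1$. It has *finite rank* if $A$ is a matrix algebra, and then it has a class $[\mathfrak v]=[p_{v^1},p_{v^2},p_{v^0},\bar u]\in K^0(X,Y)$.

These notions agree with Kubota's for the cover by open stars, up to a constant factor in ε. In one direction, evaluate a Čech cocycle at a point of each overlap. The other direction is [K1, Lemma 4.4]. On manifolds they agree in the same sense with the definition by curvature [K1, §4].

We triangulate $Y\times[0,1]$ in the standard way, using an ordering of the vertices.

**Lemma 1.** Let $v$ be an ε-cocycle on $Y\times[0,1]$. Its vertical edges form a $2\varepsilon$-intertwiner $u:v|_0\to v|_1$, and $\bar u$ is homotopic to the isomorphism obtained by trivializing the bundle along $[0,1]$.

*Proof.* Each vertical square consists of two triangles, which gives the estimate. After conjugating by unitaries at the top vertices, we may assume $u=1$. Then $v$ is within $2\varepsilon$ of the pull-back of $v|_0$, for which the claim is clear. The projections of these two cocycles are $O(\varepsilon)$-close. ∎

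**Lemma 2.** A stably relative ε-cocycle $\mathfrak v$ over $Q=\prod_\omega M_{d_n}$ lifts to stably relative $\varepsilon_n$-cocycles $\mathfrak v_n$ over $M_{d_n}$ with $\lim_\omega\varepsilon_n\le\varepsilon$. Lifts given on a subpair can be kept, as can equalities $v^1_{ij}=v^2_{ij}$.

There is a homomorphism ν from $K_0(C(X)\otimes Q)$ to the algebraic ultrapower $\prod_\omega K^0(X)$ such that
$$\nu[v^s]=([v^s_n])_n,\qquad \nu\big(x\otimes[(f_n)_n]\big)=(\operatorname{rank}(f_n)\,x)_n$$
for $s=1,2$, $x\in K^0(X)$ and projections $f_n$.

*Proof.* Lift $z$ to projections, and lift each of the finitely many unitaries to unitaries in the appropriate corners. To define ν, map $C(X)\otimes Q$ to $\prod_\omega C(X,M_{d_n})$ and lift projections. Lifts of equivalent projections are equivalent for ω-almost all $n$. ∎

## 3. Reduction to finite rank

The algebra $Q$ acts faithfully on the Hilbert space ultraproduct $H_\omega=\prod_\omega\mathbb C^{d_n}$. A rank-one operator on $H_\omega$ is represented by a sequence of rank-one matrices. Hence **$Q$ contains all compact operators on $H_\omega$**.

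Call a unitary representation π of $G$ on a separable Hilbert space $H$ *matricial* if there are a homomorphism $\iota:G\to U(Q)$ and an isometry $V:H\to H_\omega$ with $\iota(g)V=V\pi(g)$. Finite-dimensional representations are matricial. The property is preserved by pull-back along homomorphisms and by twisting with characters.

**Lemma 3.** Matricial representations are closed under countable direct sums and weak containment. The following are equivalent: $G$ is MF; homomorphisms to groups $U(Q)$ separate the points of $G$; the regular representation $\lambda_G$ is matricial.

*Proof.* Let $\mathcal P(G)$ be the set of functions φ with the following property. For each finite $S\subset G$ and $\delta>0$ there are a map $\rho:G\to U(d)$ and a unit vector ξ with
$$\|\rho(g)\rho(h)-\rho(gh)\|<\delta,\qquad|\langle\rho(g)\xi,\xi\rangle-\varphi(g)|<\delta\qquad(g,h\in S).$$
This set is closed under pointwise limits, convex combinations (use direct sums) and products (use tensor products). It contains the diagonal coefficients of unit vectors in matricial representations.

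Conversely, suppose $\pi=\bigoplus_j\pi_j$, where $\pi_j$ has a cyclic unit vector with coefficient in $\mathcal P(G)$. Exhaust $G$ by finite sets $S_n$, and choose data $(\rho_{j,n},\xi_{j,n})$ for $(S_n,1/n)$. The maps $\bigoplus_{j\le n}\rho_{j,n}$ define a homomorphism ι, and the vectors $(\xi_{j,n})_n$ generate orthogonal copies of the $\pi_j$. So π is matricial exactly when all its normalized diagonal coefficients lie in $\mathcal P(G)$. This proves the first assertion.

If $\iota(g)\neq1$, some $\varphi\in\mathcal P(G)$ has $\varphi(g)\ne1$, and then $|1+\varphi(g)|/2<1$. If points are separated, products of such functions $(1+\varphi)/2$ converge to $\delta_1$, as in [Da, §3]. So $\lambda_G$ is matricial. The other implications are immediate. ∎

The next lemma is a group form of Shulman's theorem on doubles [Sh]. We include a short proof.

**Lemma 4.** If Γ is MF and $\Lambda\le\Gamma$, then $\Gamma*_\Lambda\Gamma$ is MF.

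*Proof.* The double embeds in $G=\langle\Gamma,s\mid[s,\Lambda]=1\rangle$. Put $\lambda=\lambda_G$. By Lemma 3, $\lambda|_\Gamma$ is matricial, say via $(\iota,V)$.

Write $\lambda(s)=e^{iT}$, with $T$ bounded, self-adjoint and commuting with $\lambda(\Lambda)$. Let $h_m$ be an approximate unit of the compact operators that is quasicentral for $\lambda(G)$. The unitaries $u_m=\exp(ih_mTh_m)$ are compact perturbations of 1. They converge strongly to $\lambda(s)$ and asymptotically commute in norm with $\lambda(\Lambda)$.

Define homomorphisms $\Gamma*\langle s\rangle\to U(Q)$ by ι and $s\mapsto1+V(u_m-1)V^*$. They satisfy each relation of $G$ asymptotically, and their coefficients at $V\delta_1$ converge to that of λ at $\delta_1$. Lifting to matrices gives $\delta_1\in\mathcal P(G)$. ∎

Let $D$ be either ℂ or the UHF algebra $\bigotimes_{m\ge1}M_m$, so that $K_0(D)$ is ℤ or ℚ. Put $J=\mathcal K(\ell^2)\otimes D$. Represent $J$ and its multiplier algebra $M(J)$ on $H=\ell^2$, respectively on $H=\ell^2\otimes\bigotimes_m(\mathbb C^m,e_1)$. For $\pi:G\to U(M(J))$ put
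$$E_\pi=\{(b,T)\in C^*G\oplus M(J):T-\pi(b)\in J\}.$$
This is a version of the coefficient algebra in [HS] and [K1]. It contains $J$ as an ideal.

**Proposition 5.** Suppose π is matricial on $H$. Let $\mathfrak v$ be a stably relative ε-cocycle over $E_\pi$, where $\varepsilon>0$, with $v^1\equiv v^2$ modulo $J$. Let
$$y=[p_{v^1},p_{v^2}]\in K_0(C(X)\otimes J)=K^0(X)\otimes K_0(D)$$
be the difference class. Then there is a finite-rank stably relative $2\varepsilon$-cocycle $\mathfrak w$ with
$$[w^1]-[w^2]=ry\quad\text{in }K^0(X)\otimes K_0(D).$$
Here $r$ is a positive integer, and $r=1$ if $D=\mathbb C$. Moreover $w^1_{ij}=w^2_{ij}$ whenever $v^1_{ij}=v^2_{ij}$.

*Proof.* Choose $(\iota,V)$ for π. If $D=\mathbb C$, put $P_m=1$. Otherwise let $P_m$ be the projection onto
$$\ell^2\otimes\mathbb C^1\otimes\dots\otimes\mathbb C^m\otimes e_1\otimes e_1\otimes\cdots.$$
For $k\in J$, the operator $P_mkP_m$ is compact and $\|[P_m,k]\|\to0$. Both facts can be checked on finite tensors. Define
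$$\Theta_m:E_\pi\to Q,\qquad\Theta_m(b,\pi(b)+k)=\iota(b)+VP_mkP_mV^*.$$
These maps are unital, linear, \*-preserving and of norm at most 3. Since $k$ and $\pi(b)k$ both lie in $J$,
$$\|\pi(b)P_mkP_m-P_m\pi(b)kP_m\|\to0.$$
Also $\|P_mkP_mk'P_m-P_mkk'P_m\|\to0$. Together with $\iota(b)V=V\pi(b)$, this shows that the $\Theta_m$ are asymptotically multiplicative.

Let $f=e\otimes1_D$, where $e$ is a rank-one projection. Then $\Theta_m(f)$ is represented by projections of constant rank $r_m$, equal to $1$ if $D=\mathbb C$ and to $m!$ otherwise.

Take a countable dense unital $\mathbb Q[i]$-\*-subalgebra of $E_\pi$ containing $f$. For its elements $x$, choose lifts $(\Theta_{m,n}(x))_n$ of $\Theta_m(x)$, using the above projections for $f$. Enumerate the norms of these lifts and their defects from being a unital \*-homomorphism. Choose $n(m)$ so that the first $m$ of these quantities are within $1/m$ of their ω-limits. Then $x\mapsto(\Theta_{m,n(m)}(x))_m$ extends to a unital \*-homomorphism Θ from $E_\pi$ to a matrix ultraproduct, and $\Theta(f)$ has ranks $r_m$.

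Lift $\Theta(\mathfrak v)$ to cocycles $\mathfrak w_m$ by Lemma 2. Write $qy=x\otimes[f]$ with $x\in K^0(X)$ and an integer $q\geq1$, taking $q=1$ if $D=\mathbb C$. Applying ν gives $q([w^1_m]-[w^2_m])=r_mx$ for ω-almost all $m$. So ω-almost every $\mathfrak w_m$ works. ∎

## 4. Proof of Theorem B

Let $n=\dim M$. Triangulate $M$ smoothly with $N$ full, and extend the triangulation over each $N\times[l,l+1]$. Fix a rank-$r$ bundle $\mathcal B\to S^n$ with unitary connection such that $[\mathcal B]-r$ is the Bott generator. Let $f:\bar M_\infty\to S^n$ be an area-δ-contracting map from one of the given covers, of degree $d\ne0$ and constant outside a compact set.

**Step 1: a cocycle on the cover.** Choose frames of $f^*\mathcal B$ at the vertices, depending only on their images under $f$. Parallel transport along edges gives a $C\delta$-cocycle $a$, equal to 1 on all but finitely many edges. The constant $C$ is independent of $f$ and of the cover. Indeed, the holonomy of a triangle differs from 1 by at most its area times the curvature norm, and the areas are uniformly bounded.

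Let $\tau_{i,x}$ denote parallel transport along the straight segment from $x$ to a vertex $i$ of its simplex. The isometric embedding $\xi\mapsto(\sqrt{t_i}\,\tau_{i,x}\xi)_i$ of $f^*\mathcal B$ has range projection $O(\delta)$-close to $p_a$, and equal to it outside a compact set. By Hopf's degree theorem,
$$[p_a,p_1]=f^*([\mathcal B]-r)=d\beta\in K^0_c(\bar M_\infty).$$

**Step 2: push-forward.** This step follows [HS]. Let $F$ be the fibre of the cover, and let π be the permutation representation of $\pi_1M$ on $\ell^2(F)\otimes\mathbb C^r$. If $F$ is finite, add an infinite trivial summand. By Lemma 3, π is matricial.

Let $g_{ij}\in\pi_1M$ be a cocycle describing the universal cover. Put $v^2_{ij}=(g_{ij},\pi(g_{ij}))\in E_\pi$, with $D=\mathbb C$. Define $v^1_{ij}$ in the same way, but weight the permutation by the values of $a$ on the lifts of the edge $ij$. Then $v^1$ is a $C\delta$-cocycle congruent to $v^2$ modulo $J$. For large $k$, the two agree outside the interior of $M_k=M\cup N\times[0,k]$.

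The projection $p_{v^1}(x)$ acts as the direct sum of the $p_a(\bar x)$ over the lifts $\bar x$ of $x$, and likewise for $p_{v^2}$ and $p_1$. So $[p_{v^1},p_{v^2}]$ is the transfer of $d\beta$. Representing β in one sheet over an evenly covered ball shows that this transfer is $d\beta\in K^0(M_k,\partial M_k)$.

**Step 3: finite rank.** Extend both cocycles to the double of $M_k$, using $v^2$ on the second half. Proposition 5 gives finite-rank $2C\delta$-cocycles $w^1,w^2$ that agree on the second half and satisfy $[w^1]-[w^2]=d\beta$. The double retracts onto its second half, so $K^0(M_k,\partial M_k)$ injects into its K-theory. Hence the relative cocycle $(w^1,w^2,1)$ on $(M_k,\partial M_k)$ has class $d\beta$.

**Step 4: removing the collar.** This is the argument of [K1, Lemma 5.2]. Let $c^0,\dots,c^{2k}$ be the restrictions of $w^1$ to the levels $0,\dots,k$ of the collar, followed by those of $w^2$ to the levels $k-1,\dots,0$. Lemma 1 gives $4C\delta$-intertwiners $c^l\to c^{l+1}$. Put $w^0=c^1\oplus\dots\oplus c^{2k-1}$. Their direct sum, followed by a reordering, is a $4C\delta$-intertwiner
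$$u:c^0\oplus w^0\to c^{2k}\oplus w^0.$$

Identify the bundles of all the $c^l$ with that of $c^0$ by the successive isomorphisms. Then $\bar u$ becomes a cyclic permutation, which is homotopic to the identity in $U(2k)$. By Lemma 1, $(w^1|_M,w^2|_M,w^0,u)$ therefore has class $d\beta$. Its defect is at most $4C\delta$, and δ was arbitrary. ∎

## 5. Proof of Theorem A

### Input from KK-theory

As in [Da, K2], we use the dual assembly map. We need the following facts from [MN, §§4, 5, 7, 8]. Let $\langle\mathcal{CI}\rangle\subset KK^G$ be the localizing subcategory generated by algebras induced from finite subgroups.

* There is a *Dirac morphism* $\mathsf d\in KK^G(\mathsf P,\mathbb C)$. It is characterized by $\mathsf P\in\langle\mathcal{CI}\rangle$ and invertibility on restriction to each finite subgroup. The quotient map $q_G:\mathsf P\rtimes G\to\mathsf P\rtimes_rG$ is a KK-equivalence.
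* There is an isomorphism $RKK^G(\underline EG;\mathbb C,D)\cong KK^G(\mathsf P,D)$. It takes the pull-back $p^*x$ of $x\in KK^G(\mathbb C,D)$ to $x\circ\mathsf d$.
* That $G$ has a γ-element means that $\eta\circ\mathsf d=1_{\mathsf P}$ for some $\eta\in KK^G(\mathbb C,\mathsf P)$. A γ-element in Kasparov's sense provides one.
* If $G$ has the Haagerup property, then $\langle\mathcal{CI}\rangle=KK^G$, by [HK].

We also use [DE, Theorem 3.8]. Let $A$ be separable, and suppose a Cuntz pair $\varphi_1,\varphi_2:A\to M(J)$ represents $0\in KK(A,D)$. Then there are a \*-homomorphism $\varphi_0:A\to M(J)$ and unitaries $u_t\in1+M_2(J)$ such that $u_t(\varphi_1\oplus\varphi_0)u_t^*\to\varphi_2\oplus\varphi_0$ pointwise in norm.

Take a locally finite model of $\underline EG$, such as a telescope of Rips complexes, and put $\underline BG=\underline EG/G$. The map $BG\to\underline BG$ is a rational homology equivalence. For $D$ the UHF algebra, the Chern character therefore gives a natural isomorphism
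$$RK^0(\underline BG;D)\cong\prod_kH^{2k}(G).\tag{1}$$
The $\lim^1$ term vanishes because the groups of finite subcomplexes are finite-dimensional vector spaces.

**Lemma 6.** Let $\phi:\Lambda\to\Gamma$ be a homomorphism, and suppose Γ has a γ-element.

(a) If the preimages of finite subgroups have the Haagerup property, then Λ has a γ-element.

(b) For every $c\in RK^0(\underline B\Gamma;D)$ there is $a\in KK(C^*_r\Gamma,D)$ whose product with the Mishchenko bundle of any finite complex $X\to B\Gamma$ is $c|_X$. If $\ker\phi$ is amenable and $\phi^*c=0$, we can also arrange that $\phi^*a=0$ in $KK(C^*_r\Lambda,D)$.

*Proof.* (a) Consider an algebra induced from a finite subgroup $F\le\Gamma$. Its pull-back to Λ is a direct sum of algebras induced from the Haagerup groups $\phi^{-1}(gFg^{-1})$, so it lies in $\langle\mathcal{CI}\rangle$. Since $\phi^*$ preserves triangles and direct sums, $\phi^*\mathsf P\in\langle\mathcal{CI}\rangle$. Hence $\phi^*\mathsf d$ is a Dirac morphism for Λ, with left inverse $\phi^*\eta$.

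(b) Pull $c$ back to $\tilde c\in RKK^\Gamma(\underline E\Gamma;\mathbb C,D)$, and let $y\in KK^\Gamma(\mathsf P,D)$ correspond to $\tilde c$. Put $x=y\circ\eta$. Then $x\circ\mathsf d=y$, so $p^*x=\tilde c$.

Let a hat denote maximal descent followed by the augmentation $D\otimes C^*\Gamma\to D$, and let $j_r$ denote reduced descent. Define
$$a=\hat y\circ q_\Gamma^{-1}\circ j_r(\eta).$$
Its pull-back to $C^*\Gamma$ is $\hat x$. The product of $\hat x$ with the Mishchenko bundle is the image of $x$ in $RKK^\Gamma(\tilde X;\mathbb C,D)=K^0(X;D)$, where $\tilde X$ is the Γ-cover [Ka, §6]. This image is $c|_X$.

Now suppose $\ker\phi$ is amenable and $\phi^*c=0$. The class $p^*\phi^*x$ is the pull-back of $\phi^*c$ to $\underline E\Lambda$, so it vanishes. Since $\phi^*\mathsf d$ is a Dirac morphism, $\phi^*y=\phi^*x\circ\phi^*\mathsf d=0$. Amenability gives maps $A\rtimes_r\Lambda\to A\rtimes_r\Gamma$, natural in the Γ-algebra $A$. Naturality of descent yields
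$$\phi^*a=\widehat{\phi^*y}\circ q_\Lambda^{-1}\circ j_r(\phi^*\eta)=0.\qquad∎$$

**Proposition 7.** Let Γ and Λ be MF, let Γ have a γ-element, and let $\phi:\Lambda\to\Gamma$ have amenable kernel. Let $(X,Y)\to(B\Gamma,B\Lambda)$ be a map from a finite pair. Let $c\in RK^0(\underline B\Gamma;D)$ have rank zero, with $\phi^*c=0$. Then for every ε there is a finite-rank stably relative ε-cocycle $\mathfrak w$ with
$$[w^1]-[w^2]=r\,c|_X\quad\text{in }K^0(X)\otimes K_0(D).$$
Here $r\geq1$, and $r=1$ if $D=\mathbb C$. If $Y=\emptyset$, then Λ and the conditions involving it can be omitted.

*Proof.* Represent the class $a$ of Lemma 6 by a Cuntz pair $\varphi_1,\varphi_2:C^*_r\Gamma\to M(J)$. Apply [DE] to its pull-back to $C^*_r\Lambda$, obtaining $\varphi_0$ and $u_t$. For $s=0,1,2$ put
$$\pi_s(g)=\varphi_s(g)+1-\varphi_s(1).$$
On $H$, each $\pi_s$ is weakly contained in the sum of the regular and trivial representations. By Lemma 3 it is matricial. So is the representation
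$$\pi(g,l,\pm1)=\pi_2(g)\oplus\pm\pi_0(l)$$
of $G=\Gamma\times\Lambda\times\{\pm1\}$ in the multiplier algebra of $M_2(J)\cong J$.

Let $\zeta\in C^*G$ be the averaging projection of $\{\pm1\}$, so that $\pi(\zeta)=1\oplus0$. Choose cocycles $g_{ij}\in\Gamma$ on $X$ and $l_{ij}\in\Lambda$ on $Y$ describing the covers, with $g_{ij}=\phi(l_{ij})$ on $Y$. In $E_\pi$, put $z=(\zeta,1\oplus0)$, $u_i=(1,u_t)$, and
$$v^s_{ij}=\big(\zeta g_{ij},\,\pi_s(g_{ij})\oplus0\big)\quad(s=1,2),\qquad v^0_{ij}=\big((1-\zeta)l_{ij},\,0\oplus\pi_0(l_{ij})\big).$$
For large $t$ this is a stably relative $\varepsilon/2$-cocycle. Its difference class is $c|_X$, because the trivial summands $1-\varphi_s(1)$ contribute $-\operatorname{rank}c=0$. Apply Proposition 5. If $Y=\emptyset$, use just $G=\Gamma$ and $\pi=\pi_2$. ∎

In the rest of the section, we build simplicial models $(B\Gamma,B\Lambda)\supset(X,Y)$ by attaching cells, first to $Y$ and then to $X\cup B\Lambda$. We do the same for $(B\Gamma,B\phi\Lambda)$. We write $j$ for the maps between absolute and relative groups.

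### Proof of A(1)

Suppose $\xi\in H_{ev}(X,Y)$ vanishes in $H_*(B\Gamma,B\Lambda)$. Then it vanishes in some finite subpair $(X',Y')\supset(X,Y)$. By duality it suffices to show that ξ annihilates $V^s_\varepsilon$ for small ε.

Otherwise there are finite-rank stably relative $\varepsilon_n$-cocycles $\mathfrak v_n$ with $\varepsilon_n\to0$ and $\langle\operatorname{ch}[\mathfrak v_n],\xi\rangle\ne0$. They define a stably relative 0-cocycle over a matrix ultraproduct.

A 0-cocycle is a local system. By the definition of the MF quotient, the holonomies of $v^1,v^2$ factor through Γ, and that of $v^0$ factors through Λ. So these local systems extend over $B\Gamma$ and $B\Lambda$. The intertwiner extends too, because $\pi_1Y\to\Lambda$ is onto.

By Lemma 2, ω-almost every $\mathfrak v_n$ extends to $(X',Y')$ with small defect. Its class then pairs trivially with ξ, a contradiction.

For relative cocycles there is no $v^0$, and the holonomies on $Y$ factor through $\phi\Lambda$. The same argument applies to them, and to the absolute case. ∎

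### Proof of A(2)

Proposition 7 with $Y=\emptyset$, formula (1), and the trivial line bundle give the following.

$(*)$ *If $G$ is MF and has a γ-element, and $Z\to BG$ is a map from a finite complex, then the image of $H^{ev}(G)$ lies in $AF(Z)$.*

This proves $AF(X)=I(\Gamma)$.

Next put $\hat\Gamma=\Gamma*_{\phi\Lambda}\Gamma$. It is MF by Lemma 4. The kernel of the folding map $\hat\Gamma\to\Gamma$ acts freely on the Bass–Serre tree. Preimages of finite subgroups are therefore virtually free, and $\hat\Gamma$ has a γ-element by Lemma 6(a).

The double $\hat X=X_1\cup_YX_2$ of $X$ maps to $B\hat\Gamma=B\Gamma\cup_{B\phi\Lambda}B\Gamma$. Consider
$$\sigma:H^*(\hat X)\to H^*(\hat X,X_2)=H^*(X,Y),\qquad\sigma(x)=x-\mathrm{fold}^*(x|_{X_2}).$$
The corresponding map for $B\hat\Gamma$ is onto. So $(*)$ gives $I(\Gamma,\phi\Lambda)\subset\sigma(AF(\hat X))$.

An ε-cocycle $v$ on $\hat X$ gives a relative ε-cocycle $(v|_{X_1},v|_{X_2},1)$ with Chern character $\sigma(\operatorname{ch}[v])$. Hence $\sigma(AF(\hat X))\subset AF(X,Y)$. ∎

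### Proof of A(3)

We first construct boundary classes. Triangulate $S^1$ with three vertices. Given an ε-cocycle $v$ on $Y\times S^1$, let $v^0$ be its restriction to one level, and let $u$ be its holonomy around the circles. By Lemma 1, $u$ is a $6\varepsilon$-intertwiner, and the bundle of $v$ is the mapping torus of $\bar u$. Thus $[\bar u]\in K^{-1}(Y)$ is, up to sign, the $S^1$-component of $[v]$. The class of $(0,0,v^0,u)$ is the coboundary of $[\bar u]$ [K1, §2].

The group $\Lambda\times\mathbb Z$ is MF and has a γ-element, by Lemmas 3 and 6(a).

Let $\xi\in H_{ev}(X,Y)$ have nonzero image in $H_*(B\Gamma,B\Lambda)$. By duality it suffices to show that ξ does not annihilate any $V^s_\varepsilon$.

*Case 1: $\partial\xi$ is nonzero in $H_*(\Lambda)$.* Then $\partial\xi\times[S^1]$ is nonzero in $H_{ev}(\Lambda\times\mathbb Z)$. By $(*)$, it pairs nontrivially with arbitrarily flat cocycles on $Y\times S^1$. The resulting classes $[0,0,v^0,u]$ pair nontrivially with ξ.

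*Case 2: $\partial\xi$ vanishes in $H_*(\Lambda)$.* Cocycles restrict to subpairs, so we may enlarge $(X,Y)$ inside $(B\Gamma,B\Lambda)$ and assume $\xi=j_*\xi'$ with $\xi'\in H_{ev}(X)$. The image of $\xi'$ in $H_*(\Gamma)$ is not in $\phi_*H_*(\Lambda)$. So there is $c\in\prod_kH^{2k}(\Gamma)$ with $\phi^*c=0$ and $\langle c,\xi'\rangle\ne0$. It has rank zero because $\phi^*c=0$. By (1) and Proposition 7, there are arbitrarily flat $\mathfrak w$ with
$$\langle\operatorname{ch}[\mathfrak w],\xi\rangle=r\langle c,\xi'\rangle\ne0.$$

Finally, suppose $(X,Y)=(B\Gamma,B\Lambda)$. The groups are then torsion-free, so $\underline B=B$, and we use $D=\mathbb C$. Given $x\in K^0(X,Y)$, Proposition 7 gives an ε-flat $\mathfrak w$ with $j^*[\mathfrak w]=j^*x$. So $x-[\mathfrak w]$ is the coboundary of an element of $K^{-1}(Y)$. That element is the $S^1$-component of a rank-zero class on $B(\Lambda\times\mathbb Z)$, which by Proposition 7 is a difference of $\varepsilon/6$-flat classes. Apply the boundary construction. Since ε-flat stably relative classes form a subgroup, $x$ is such a class. ∎

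### Proof of A(4)

Let $\mathcal N_{2k}=\mathbb Z^{2k}\times\mathbb Z$ be the Heisenberg group with product
$$(v,s)(v',s')=(v+v',\,s+s'+\Omega(v,v')),$$
where Ω is the standard symplectic form. Let $S\le Sp_4(\mathbb Z)$ be torsion-free of finite index, acting on the first summand of $\mathbb Z^{10}=\mathbb Z^4\oplus\mathbb Z^6$. Consider
$$\phi:\Lambda=\mathcal N_{10}\rtimes S\longrightarrow\Gamma=\mathbb Z^6.$$
Both groups are residually finite and have finite classifying spaces. Take $(X,Y)=(B\Gamma,B\Lambda)$.

The kernel $\Delta=\mathcal N_4\rtimes S$ is a central extension of the Kazhdan group $\mathbb Z^4\rtimes S$ and has finite abelianization. So Δ has property (T) [BHV, Theorem 1.7.11].

The group Λ is a central extension of $(\mathbb Z^4\rtimes S)\times\mathbb Z^6$. Its class is a sum $\alpha_4+\alpha_6$ of classes from the two factors, with $\alpha_6^3\neq0$. Doubling on $\mathbb Z^4$ multiplies $\alpha_4^3$ by $2^6$. By the Hochschild–Serre spectral sequence, its eigenvalues on $H^*(\mathbb Z^4\rtimes S)$ are among $2^0,\dots,2^4$. Hence $\alpha_4^3=0$. Since $\alpha_4+\alpha_6$ vanishes on Λ, we get $\phi^*\alpha_6^3=0$. Thus $j^*H^{ev}(X,Y)\ne0$.

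We show that $j^*AF^s(X,Y)=0$. A sequence of stably relative $\varepsilon_n$-cocycles with $\varepsilon_n\to0$ gives holonomy representations in corners of some $Q$, with
$$\pi_1\phi\oplus\pi_0\cong\pi_2\phi\oplus\pi_0.$$
The Kazhdan projection of Δ is central in $C^*\Lambda$. Cutting down by it gives $\pi_1\oplus\pi_0'\cong\pi_2\oplus\pi_0'$, where $\pi_0'$ is now a representation of Γ. So $[v^1]=[v^2]$ in $K_0(C(X)\otimes Q)$. By Lemma 2, $[v^1_n]=[v^2_n]$ for ω-almost all $n$. The sequence was arbitrary, so $j^*V^s_\varepsilon=0$ for small ε. ∎

**Remark.** Even the absolute case of Theorem A covers groups that are not quasidiagonal. De Cornulier's finitely presented Kazhdan group [C] has a central subgroup $\mathbb Z[1/p]/\mathbb Z$ with linear quotient. It is MF [Da, §3], and it has a γ-element by Lemma 6(a).

Suppose it were quasidiagonal. Compress its completely positive approximations to a nontrivial spectral subspace of an element $g$ of order $p$ in that subgroup. This gives an amenable trace with $\tau(g)\neq1$. By [Ki], amenable traces on a Kazhdan group are limits of normalized finite-dimensional characters. But finite-dimensional representations kill the divisible subgroup, by Malcev's theorem. This is a contradiction.

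## 6. Proof of Theorem C

Non-MF groups were found in 2026, using a Kazhdan subgroup conjugated properly into itself; see the appendix of [FSS] for that argument and its history. We adapt the idea to obtain a finite classifying space, and give the full proof.

**Proposition 8.** There are a group $W$ with a finite 7-dimensional classifying space and an element $w\in W$ of infinite order that is trivial in $W_{MF}$.

*Proof.* Let $L=\mathbb Z^3\rtimes\Gamma(3)$, where $\Gamma(3)\le SL_3(\mathbb Z)$ is the level-3 congruence subgroup. The group $L$ has property (T) [BHV]. It has a finite 6-dimensional classifying space, since $\Gamma(3)$ has a finite 3-dimensional one [So].

Put $\theta(v,g)=(2v,g)$. Choose $l_0\in L\setminus\theta(L)$ and nontrivial generators $l_1,\dots,l_k$ of $L$. Define
$$W_0=\langle L,t,c\mid tlt^{-1}=\theta(l),\ [c,\theta(l)]=1\ \ (l\in L)\rangle,\qquad w=c^{-1}l_0cl_0^{-1}.$$
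The group $W_0$ is torsion-free, and $w\ne1$ by Britton's lemma. So we may form the multiple HNN extension
$$W=\langle W_0,s_0,\dots,s_k\mid s_0ws_0^{-1}=c,\ \ s_iws_i^{-1}=l_i\ \ (1\le i\le k)\rangle.$$
The associated graphs of spaces give a finite 7-dimensional $BW$.

Let $\rho:W\to U(Q)$ be a homomorphism. Let $p\in Q$ be the image of the Kazhdan projection of $L$, and put $q=1-p$. It suffices to prove $q=0$, since then ρ kills $L$ and hence $w$.

Suppose $q\neq0$, and represent it by projections of ranks $r_n\ge1$. Let $\mathcal I\subset Q$ be the algebraic ideal of elements having a representative of rank $O(r_n)$. Let $\mathcal H$ be the Hilbert space ultraproduct of the spaces $\mathcal H_n=M_{d_n}$ with inner product $\operatorname{Tr}(y^*x)/r_n$. The estimate
$$\|x\|_{\mathcal H_n}\le\|x\|\,(\operatorname{rank}x/r_n)^{1/2}$$
gives a well-defined $Q$-bimodule map $\mathcal I\to\mathcal H$, $x\mapsto\hat x$, with $\|\hat q\|=1$. Its kernel $\mathcal I_0$ is also an ideal of $Q$. So
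$$R=\{g:\rho(g)-1\in\mathcal I\},\qquad R_0=\{g:\rho(g)-1\in\mathcal I_0\}$$
are normal subgroups of $W$. For $l\in L$ we have $\rho(l)-1=(\rho(l)-1)q$. Hence $L\subset R$, and so $c\in R$.

Since $\|\operatorname{Ad}u-\operatorname{Ad}u'\|\le2\|u-u'\|$ on $\mathcal H_n$, conjugation defines a homomorphism from $W$ to the unitary group of $Q'=\prod_\omega B(\mathcal H_n)$. This algebra acts on $\mathcal H$. Let $P\le P'$ be the images in $Q'$ of the Kazhdan projections of $L$ and $\theta(L)$. They are conjugate by the image of $t$. The C\*-algebra $Q'$ is finite, so $P=P'$.

Thus every vector of $\mathcal H$ fixed under conjugation by $\theta(L)$ is fixed by $L$. Applied to $\widehat{\rho(c)-1}$, this gives $\rho(l_0cl_0^{-1})-\rho(c)\in\mathcal I_0$. So $w\in R_0$, and therefore $L\subset R_0$.

It follows that $\hat q$ is fixed by left multiplication by $\rho(L)$. Then $\hat q=p\hat q=\widehat{pq}=0$, a contradiction. ∎

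The space $I(\Gamma)$ is a graded subring of $H^{ev}(M)$. By Theorem A(1), all Chern numbers of sufficiently flat bundles therefore vanish if $[M]$ maps to zero in $H_n((\pi_1M)_{MF})$. We construct two families with this property.

We use one more observation. A proper Lipschitz map to $\mathbb R^n$ of nonzero degree gives hypersphericity: rescale it, then compose with a fixed degree-one map $\kappa:\mathbb R^n\to S^n$ that is constant outside the unit ball.

### Examples for $n\ge4$

Form $K$ from $T^n$ and the 2-skeleton of $BW$, joining the first coordinate circle to the loop $w$ by a cylinder. Then $\pi_1K=\mathbb Z^n*_{\mathbb Z}W$. Framed surgery on 0- and 1-spheres turns $T^n\to K$ into a $\pi_1$-isomorphism $M\to K$, where $M$ is stably parallelizable and $[M]$ maps to $[T^n]$. The first circle dies in the MF quotient, so $[M]$ maps to zero in the homology of that quotient.

Give $K$ a piecewise Euclidean length metric. The universal cover $\tilde K$ is the union of one copy of $\mathbb R^n$ and branches $R_y$, $y\in\mathbb Z^{n-1}$. The branch $R_y$ is a translate of $R_0$ and is attached along the line $\ell_y=\mathbb R\times\{y\}$.

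The distance in $\tilde K$ between points of $\ell_0$ tends to infinity with their Euclidean distance. Hence there is an odd, piecewise linear homeomorphism $h:\mathbb R\to\mathbb R$, concave and increasing on $[0,\infty)$, that grows slowly enough to be Lipschitz on $\ell_0$ for the metric of $\tilde K$. Extend it to a Lipschitz function on $R_0$, and translate this to functions $h_y$ on $R_y$. Define $\Phi:\tilde K\to\mathbb R\times\mathbb R^{n-1}$ by
$$\Phi(x_1,x')=(h(x_1),x')\ \text{ on }\mathbb R^n,\qquad\Phi(x)=\Big(h_y(x),\ y+d(x,\ell_y)\frac{y}{|y|}\Big)\ \text{ on }R_y.$$
For $y=0$, replace $y/|y|$ by any unit vector.

The map Φ is Lipschitz. It is proper because a bound on $\Phi(x)$ bounds $|y|$ and $d(x,\ell_y)$, and then also the position of a nearest point of $\ell_y$. Each branch has image of dimension at most 2, so a generic point has exactly one preimage, and it lies in $\mathbb R^n$. The composite $\tilde M\to\tilde K\to\mathbb R^n$ is therefore proper, Lipschitz and of degree $\pm1$.

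### Aspherical examples for $n\ge16$

Now let $K$ be $BW$ joined by a cylinder to $T^2$, identifying $w$ with the first of the generators $a,b$ of $\pi_1T^2$. This is a finite aspherical 7-complex. Let $e\in H^2(K;\mathbb Z)$ restrict to a generator on $T^2$ and to zero on $BW$.

Put $m=n-1\ge15$, and let $Z$ be a smooth regular neighbourhood of $K$ in $\mathbb R^m$. We apply Davis's reflection trick [Dav]. Take a flag triangulation of $\partial Z$ with vertex set $S$. Its dual cells make $Z$ a manifold with corners, with faces indexed by $S$. Reflecting in these faces gives a closed smooth aspherical manifold
$$B=\big((\mathbb Z/2)^S\times Z\big)/\!\sim,$$
which retracts onto $Z$.

If $\rho_s$ are defining functions for the faces, then $B$ is the regular level set $\{(x,y)\in Z\times\mathbb R^S:y_s^2=\rho_s(x)\}$. So $B$ is stably parallelizable. Let $M\to B$ be the principal circle bundle whose Euler class is the pull-back of $e$. Then $M$ is closed, aspherical and stably parallelizable.

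*The fundamental class dies.* The group $\pi_1M$ is a central extension of $\pi_1B$ by the fibre class ζ. The extension splits over $W$, so some lift $\tilde a$ of $a=w$ is trivial in $(\pi_1M)_{MF}$. For any lift $\tilde b$ of $b$ we have $[\tilde a,\tilde b]=\zeta^{\pm1}$, so ζ is trivial there too. Thus the classifying map of the MF quotient factors, up to homotopy, through the $(n-1)$-manifold $B$.

*A proper Lipschitz map $\tilde B\to\mathbb R^m$.* Give $B$ an invariant metric. The group Π of all lifts of the $(\mathbb Z/2)^S$-action acts properly and cocompactly on the contractible manifold $\tilde B$. Choose a point $o$ over a corner where $m$ faces meet. It is fixed by commuting involutions $\sigma_1,\dots,\sigma_m\in\Pi$, which act on $T_o\tilde B$ as coordinate reflections.

By Smith theory, the fixed set of each $\sigma_i$ is connected, and so is their common fixed set. So each $\sigma_i$ fixes a connected, properly embedded hypersurface, which separates $\tilde B$, and these hypersurfaces have only $o$ in common. Let $F:\tilde B\to\mathbb R^m$ be given by the signed distances to them. Then $F$ is Lipschitz, $F^{-1}(0)=\{o\}$, and $F$ is a local diffeomorphism at $o$.

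To see that $F$ is proper, suppose $|F(x)|\le r$. Then $d(x,\sigma_ix)\le2r$ for all $i$. Write $x=gx'$, with $g\in\Pi$ and $x'$ in a fixed compact set. By properness of the action, the tuple $(g^{-1}\sigma_ig)_i$ has finitely many possible values. Two elements $g$ with the same tuple differ by an element centralizing every $\sigma_i$. Such elements fix $o$, so there are finitely many. Hence $F$ is proper, and it has degree $\pm1$.

*The cover $\tilde M$ is hyperspherical.* Use a connection metric on $M$. The map $\tilde M\to\tilde B$ is a trivial principal ℝ-bundle. Let $\tau:\tilde M\to\mathbb R$ be an equivariant fibre coordinate. The function $|d\tau|$ is ℝ-invariant, so it is bounded over the compact set $\{|F|\le2/\delta\}$. For sufficiently small $\delta'>0$, the map
$$\kappa\circ(\delta F,\delta'\tau):\tilde M\to S^n$$
is therefore $C\delta$-Lipschitz, with $C$ independent of δ. It is constant outside a compact set and has degree $\pm1$. This proves Theorem C. ∎
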